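\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Existence and asymptotics of time-periodic vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct time-periodic solutions of the Einstein vacuum equations on $\R^{1+n}$, for every $n\ge4$, which tend to the Minkowski metric $\eta$ at spatial infinity and are not stationary. Every sufficiently small, periodic, transverse and traceless tensor $f$ of mean zero is the incoming radiation of a vacuum metric
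\[
g=\eta+\bar h(x)+r^{-(n-1)/2}\big(f(t+r,\omega)+f_+(t-r,\omega)+O(r^{-\delta})\big),
\]
where $\bar h$ is time-independent and decays. These spacetimes are geodesically complete, and they include helically symmetric ones. The range of dimensions is sharp, since for $n=3$ such metrics are excluded by a classical argument of Papapetrou.

The proof adapts the module regularity method developed by Gell-Redman, Hassell, Shapiro and Zhang for nonlinear Helmholtz eigenfunctions. For $n=4$ the mean field of the waves is long range. We choose a gauge, as part of the solution, in which it acts as a short range perturbation on spaces with module regularity.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the existence of standing gravitational waves, that is, of non-stationary Lorentzian metrics $g$ on $\R^{1+n}$ such that
\begin{equation}\label{problem}
\Ric(g)=0,\qquad g(t+2\pi,x)=g(t,x),\qquad g\to\eta\ \text{ as } |x|\to\infty,
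\end{equation}
where $\eta=-dt^2+dx^2$. By scaling, the value of the period is immaterial. The question whether a vacuum field can oscillate forever while dying off at infinity goes back to Papapetrou \cite{Pap}, who found an obstruction for $n=3$. Later work has turned this into a series of nonexistence theorems \cite{GS,BST,AS}. We show that the obstruction is special to three space dimensions. To our knowledge, no non-stationary solution of \eqref{problem} was previously known in any dimension.

The linearized problem suggests what to look for. In wave gauge it reads $\Box h=0$, where $\Box=\pa_t^2-\Delta$ and $\Delta=\sum\pa_j^2$. Each time harmonic of $h$ solves a Helmholtz equation, so in polar coordinates $r=|x|$, $\omega=x/r$, linear standing waves behave like
\[
r^{-(n-1)/2}\big(f(t+r,\omega)+f_+(t-r,\omega)\big),
\]
and the incoming profile $f$ determines the outgoing profile $f_+$. Let $\T=\R/2\pi\mathbb Z$. By an \emph{incoming datum} we mean a real symmetric matrix function $f_{\mu\nu}(s,\omega)$ on $\T\times\Sp$ which is transverse, traceless and of mean zero:
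\begin{equation}\label{TT}
f_{0\mu}=0,\qquad \omega^if_{ij}=0,\qquad \sum_i f_{ii}=0,\qquad \int_\T f(s,\omega)\,ds=0 .
\end{equation}
Greek indices run from $0$ to $n$ and Latin indices from $1$ to $n$. For a periodic function $u$ we write $\bar u$ for its time average and $\tilde u=u-\bar u$.

\subsection{Main results}

Every small incoming datum is attained by a solution of the full equations.

\begin{thm}[Main Theorem]\label{thm:main}
Let $n\ge4$, let $k\ge 2n+5$ be an integer, and let $\delta=1/24$. If $f$ is an incoming datum and $\ep=\|f\|_{H^{k+2}(\T\times\Sp)}$ is sufficiently small, then \eqref{problem} has a solution $g=\eta+h\in H^{k+1}_\loc$, with $\|h\|_{C^2}\le C\ep$, which has the following properties.
\begin{enumerate}
\item[(i)] There is $f_+\in H^{k-2}(\T\times\Sp)$, of mean zero, such that
\begin{equation}\label{expansion}
\tilde h=r^{-(n-1)/2}\big(f(t+r,\omega)+f_+(t-r,\omega)\big)+O(r^{-(n-1)/2-\delta}).
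\end{equation}
The first and second derivatives of the remainder, and those of $\bar h$, are also $O(r^{-(n-1)/2-\delta})$. We have $\bar h=O(r^{3-n})$ if $n\ge5$, and $\bar h=O(r^{-1}\log r)$ if $n=4$.
\item[(ii)] $(\R^{1+n},g)$ is globally hyperbolic and geodesically complete.
\item[(iii)] If $f\ne0$, then $g$ is not flat, and has no timelike Killing field, on any region $\{r>R\}$.
\item[(iv)] The map $f\mapsto g$ commutes with time translations and rotations.
\end{enumerate}
For $n\ge5$ the metric is in wave gauge, and it is unique in the sense of Proposition~\ref{prop:unique}.
\end{thm}

No symmetry is assumed, but by (iv) symmetries of the datum are inherited.

\begin{cor}\label{cor:helical}
For every $n\ge4$ there are geodesically complete solutions of \eqref{problem} which have the helical Killing field $\pa_t+x_1\pa_2-x_2\pa_1$ and are not stationary near infinity.
\end{cor}

The next statement shows that the hypothesis $n\ge4$ and the power $r^{3-n}$ are both sharp. It is Papapetrou's averaging argument \cite{Pap} (see also \cite{Isa}), and we include it only to have it under hypotheses that match ours.

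\begin{prop}\label{prop:mass}
Let $n\ge3$, and let $\eta+h$ be a periodic $C^2$ vacuum metric for large $r$, with
\[
h=r^{-(n-1)/2}\big(f(t+r,\omega)+f_+(t-r,\omega)\big)+e .
\]
Suppose that $f,f_+$ are $C^2$ and of mean zero, that $f$ is a nonzero incoming datum, that $e=o(r^{-(n-3)/2})$, and that $\pa e,\pa^2e=o(r^{-(n-1)/2})$. Then $r^{n-3}\bar h_{00}$ does not tend to zero. In particular, no such metric exists when $n=3$.
\end{prop}

\begin{rem}
The field of a finite mass decays like $r^{2-n}$. Our spacetimes therefore have infinite mass, as one expects of waves that have been arriving for all time, and they are not asymptotically flat in the strong sense used in \cite{BST,AS}.
\end{rem}

\begin{rem}
The regularity $k$ can be as large as we wish, but the allowed size of $f$ depends on it, and we do not prove that $g$ is $C^\infty$. We also say nothing about metrics with $n=3$ that fail to approach $\eta$.
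\end{rem}

\subsection{Strategy of the proof}

Our starting point is the method of Gell-Redman, Hassell, Shapiro and Zhang \cite{GHSZ} for the nonlinear Helmholtz equation. They subtract an explicit incoming wave and seek the remainder in a space whose weight is above the threshold $-1/2$ for incoming oscillations and below it for outgoing ones. The linear operator is invertible on such a space. They then add regularity with respect to a module of vector fields with growing coefficients. This preserves invertibility and makes products decay faster, so that a contraction argument closes. We follow this plan, with three changes.

First, the Einstein equations are quasilinear and couple all the time harmonics. We must invert a wave operator with time-dependent coefficients of finite regularity, with bounds that are uniform in the harmonic. For this we realize the anisotropic weight by a first order multiplier, which gives the weight $-1/2+\delta$ to $(\pa_t+\pa_r)u$ and the weight $-1/2-\delta$ to a general derivative.

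Second, the product estimate of \cite{GHSZ} pays one power of $r$ for the radial generator of the module, so that a quadratic nonlinearity requires $n\ge6$. We keep only the angular module and obtain the radial control from the equation.

Third, the quadratic terms have a time average of size $r^{1-n}$, which produces a mean field of size $r^{3-n}$. For $n=4$ this is a long range perturbation, and its commutators with rotations cannot be absorbed. However, a term of the wave operator that contains an angular derivative gains a factor $r^{-1}$ when that derivative is counted as a module element. After division by $g^{00}$ only two components of the metric remain dangerous, and we remove their long range part by a gauge source function that is determined along with the solution.

\subsection{Previous literature}

For $n=3$, Papapetrou's result \cite{Pap} was extended by Gibbons and Stewart \cite{GS} and by Bi\v c\'ak, Scholtz and Tod \cite{BST}. Alexakis and Schlue \cite{AS} proved, without analyticity, that asymptotically flat time-periodic vacuum spacetimes are stationary near infinity. The familiar exact periodic solutions, such as plane waves and cylindrical standing waves (see \cite{Bon,Ste}), have noncompact spatial symmetries and do not decay. Helically symmetric spacetimes with standing radiation were proposed as models of binary systems in \cite{BD,FUS}. The existence theorems that we know of in this direction concern scalar model theories \cite{BHS}. With a negative cosmological constant there are formal and numerical periodic solutions \cite{DHS,IM}, and periodic solutions of semilinear models are studied in \cite{CS,FM}. In the time-periodic Einstein--Klein--Gordon solutions of \cite{CSR} the metric is stationary.

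Slowly decaying solutions of nonlinear Helmholtz equations were constructed by Guti\'errez \cite{Gut}, and with asymptotics in \cite{GHSZ,GHS}. These results involve a single frequency. Scheider \cite{Sch} treated infinitely many harmonics for the radial cubic Klein--Gordon equation.

Test modules are due to Hassell, Melrose and Vasy \cite{HMV}, and the use of anisotropic spaces to invert non-elliptic operators follows Vasy \cite{Va}. Our multiplier combines those of Morawetz \cite{Mor} and of Dafermos and Rodnianski \cite{DR}. Metcalfe and Sogge \cite{MS} used Morawetz estimates, with only translations and rotations, for quasilinear initial-boundary value problems. Gauge source functions were introduced by Friedrich \cite{Fr}, and Hintz and Vasy \cite{HV} treat one as an unknown.

\subsection{Outline of this paper}

Section~\ref{sec:spaces} defines the function spaces, states the linear theorem and proves the product estimates. The linear theorem is proved in Section~\ref{sec:linear}. Section~\ref{sec:proof} contains the proofs of the results stated above.

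\section{Spaces with module regularity}\label{sec:spaces}

We work with real functions on $X=\T\times\R^n$, $n\ge4$, and treat tensors through their Cartesian components. A function is \emph{static} if it does not depend on $t$. We write $\pa$ for the spacetime gradient, $L=\pa_t+\pa_r$, $\underline L=\pa_t-\pa_r$, and $\nabla^\perp=\nabla-\omega\pa_r$. Throughout,
\[
\delta=\frac1{24},\qquad p=\frac{n-1}2-\delta\ \ge\ \frac{35}{24},\qquad d=n+2,
\]
and $\chi(r)$ is a smooth function equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. In this section and the next, $k$ is any integer with $k\ge2d$. Constants may depend on $n$ and $k$.

\subsection{The test module and the anisotropic spaces}

Our module is generated by the identity and the vector fields
\[
\pa_t,\qquad \pa_j,\qquad \Omega_{ij}=x_i\pa_j-x_j\pa_i .
\]
It corresponds to the module $\mathcal N$ of \cite{GHSZ}. These fields span a Lie algebra and commute with $\Box$, and their commutators with translations are translations. We write $Z^I$ for a product of $|I|$ of them, and set
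\[
\|u\|_{s;k}=\sum_{|I|\le k}\|\ang r^sZ^Iu\|_{L^2(X)},\qquad \|u\|_s=\|u\|_{s;0}.
\]
The outgoing condition is expressed by the finiteness of
\[
\|u\|_+=\|Lu\|_{-1/2+\delta}+\|\nabla^\perp u\|_{-1/2+\delta}+\|u\|_{-3/2+\delta}+\|\pa u\|_{-1/2-\delta}.
\]
We define spaces $\cY^k$ and $\cX^k$ by the norms
\[
\|F\|_{\cY^k}=\|F\|_{1/2+\delta;k},\qquad
\|w\|_{\cX^k}=\sum_{|I|\le k}\|Z^Iw\|_++\|\Box w\|_{\cY^{k-1}} .
\]
To count decay in products we use the space $\cO^{a;k}$ of functions of size $r^{-a}$, with norm
\[
\|u\|_{\cO^{a;k}}=\|u\|_{a-n/2;k}+\sum_{|I|\le k-d}\sup_X\ang r^a|Z^Iu| .
\]
These spaces decrease as $a$ increases, and time averaging is bounded on them. Multiplication by a symbol in $x$ of order $m$ maps $\cO^{a;k}$ to $\cO^{a-m;k}$. Also
\begin{equation}\label{OinY}
\cO^{a;k}\subset\cY^k\qquad\text{if }\ a\ge p+13/12 .
\end{equation}

\subsection{Admissible perturbations}

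For a symmetric matrix function $\gamma^{\alpha\beta}$ put
\[
\cA_\gamma=\pa_\alpha\gamma^{\alpha\beta}\pa_\beta,\qquad P_\gamma=\Box+\cA_\gamma .
\]
Let $\gamma^{0r}=\gamma^{0j}\omega_j$ and $\gamma^{rr}=\gamma^{ij}\omega_i\omega_j$, and similarly for lower indices. We measure $\gamma$ by
\[
[\gamma]_k=\|\gamma\|_{\cO^{1/4;k}}+\big\|(\pa\gamma,\ \gamma^{00},\ \chi\gamma^{0r},\ \chi\gamma^{rr})\big\|_{\cO^{5/4;k}} .
\]
Thus components with an angular index are allowed to be long range. Our linear result is the following.

\begin{thm}\label{thm:linear}
If $[\gamma]_k$ is sufficiently small, then for each $F\in\cY^k$ there is $w\in\cX^k$ with
\[
P_\gamma w=F,\qquad \|w\|_{\cX^k}\le C\|F\|_{\cY^k}.
\]
It is the only solution in $H^2_\loc$ with $\|w\|_+<\infty$.
\end{thm}

The proof occupies Section~\ref{sec:linear}.

\subsection{Multiplicative properties}

\begin{lemma}\label{lem:product}
If $|I|,|J|\le k$ and $|I|+|J|\le k+1$, then
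\begin{equation}\label{product}
\|Z^Iu\,Z^Jv\|_{a+a'-n/2}\le\|u\|_{\cO^{a;k}}\|v\|_{\cO^{a';k}} .
\end{equation}
Multiplication is bounded from $\cO^{a;k}\times\cO^{a';k}$ to $\cO^{a+a';k}$. If $a>0$ and $\Psi$ is a smooth function vanishing to order $j\ge1$ at the origin, then $u\mapsto\Psi(u)$ is Lipschitz from a small ball of $\cO^{a;k}$ to $\cO^{ja;k}$.
\end{lemma}

\begin{proof}
Since $k\ge2d$, one of $|I|,|J|$ is at most $k-d$, and we estimate that factor pointwise. This gives \eqref{product}, and the Leibniz rule gives the second claim. In the chain rule for $Z^I\Psi(u)$, at most one factor carries more than $k/2$ derivatives, so $\|\Psi(u)\|_{\cO^{ja;k}}\le C\|u\|^j_{\cO^{a;k}}$. The Lipschitz bound follows from $\Psi(u)-\Psi(v)=(u-v)\int_0^1\Psi'(v+s(u-v))\,ds$.
\end{proof}

The lemma is useful because elements of $\cX^k$ have the full pointwise decay of a spherical wave.

\begin{prop}\label{prop:decay}
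Let $\|w\|_{\cX^k}\le1$. Then $\|\tilde w\|_{\cO^{p;k}}+\|\pa w\|_{\cO^{p;k}}\le C$. For $|I|\le k-d$ and $r\ge1$,
\begin{equation}\label{pointwise}
\begin{aligned}
|Z^I\tilde w|+|\pa Z^Iw|&\le Cr^{-(n-1)/2},\\
|LZ^Iw|+|\pa Z^I\bar w|&\le Cr^{-(n-1)/2-\delta}.
\end{aligned}
\end{equation}
There is $f_+\in H^{k-2}(\T\times\Sp)$, of mean zero, such that $\tilde w-r^{-(n-1)/2}f_+(t-r,\omega)$ and its first and second derivatives are $O(r^{-(n-1)/2-\delta})$.
\end{prop}

\begin{proof}
Since $p-n/2=-1/2-\delta$, the $L^2$ bounds follow from the definitions and the Poincar\'e inequality $\|\tilde u\|_s\le\|\pa_tu\|_s$. Sobolev embedding gives pointwise bounds for $r\le2$. It remains to consider $r\ge1$.

Let $m=k-2-|I|\ge n-1$, write $H^m=H^m(\T\times\Sp)$, and put $U=r^{(n-1)/2}Z^I\tilde w$. Then
\begin{equation}\label{radial}
L\underline LU=r^{(n-1)/2}Z^I\Box\tilde w+r^{-2}\Big(\Delta_{\Sp}-\frac{(n-1)(n-3)}4\Big)U=:V .
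\end{equation}
We know that $r^{-1/2-\delta}U$ is bounded in $L^2([1,\infty);H^{m+2})$. Hence $r^{1/2+\delta}V$ is bounded in $L^2([1,\infty);H^m)$, and $\int_R^\infty\|V\|_{H^m}\,dr\le CR^{-\delta}$. The $r$-derivatives of
\[
(\underline LU)(s+r,r,\omega)\qquad\text{and}\qquad (LU)(s-r,r,\omega)
\]
are time translates of $V$ and $-V$. Both functions are bounded in $H^m$ for some $r\in[1,2]$. They are therefore bounded in $H^m$ for all $r\ge1$, and converge at the rate $r^{-\delta}$. The second limit is zero, because $r^{-1/2+\delta}LU\in L^2([1,\infty);H^0)$.

Now $2\pa_tU=LU+\underline LU$, and $U$ has mean zero in $t$. So $U$ is bounded in $H^m$, and equals a function of $(t-r,\omega)$ up to $O(r^{-\delta})$, while $LU=O(r^{-\delta})$ in $H^m$. Since $H^{n-1}\subset L^\infty$ and we may take $|I|$ up to $k-d+1$, this proves \eqref{pointwise} for $\tilde w$.

The case $|I|=0$ defines $f_+$ and gives the expansion, together with its time derivatives. For space derivatives we use
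\begin{equation}\label{angular}
\pa_j=\omega_j\pa_r+\nabla_j^\perp,\qquad \nabla_j^\perp=r^{-1}\sum_i\omega_i\Omega_{ij}.
\end{equation}
It shows that $\pa_ju=-\omega_j\pa_tu+O(r^{-(n-1)/2-\delta})$ when $u$ is $\tilde w$, or $r^{-(n-1)/2}f_+(t-r,\omega)$, or a first derivative of either.

Finally let $u=Z^J\bar w$ with $|J|\le k-1$. Then $\|u\|_{-3/2+\delta}+\|\Delta u\|_{1/2+\delta}\le C$. Elliptic estimates on rescaled dyadic annuli give $\|\nabla u\|_{-1/2+\delta}+\|\nabla^2u\|_{1/2+\delta}\le C$. Consequently
\[
\int_{|x|=R}|\nabla u|^2\le C\int_{R<|x|<2R}\big(R^{-1}|\nabla u|^2+R|\nabla^2u|^2\big)\le CR^{-2\delta}.
\]
Sobolev embedding on the sphere, using at most $n-1$ rotations, gives \eqref{pointwise} for $\bar w$.
\end{proof}

The next lemma says that admissible perturbations are short range relative to the module. It plays the role of the $P$-criticality of $\mathcal N$ in \cite{GHSZ}.

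\begin{lemma}\label{lem:critical}
We have
\begin{align}
\|\cA_\gamma u\|_{\cY^k}&\le C[\gamma]_k\|\pa u\|_{\cO^{p;k+1}},\label{A1}\\
\|\cA_\gamma u\|_{\cY^{k-1}}+\sum_{|I|\le k}\|[Z^I,\cA_\gamma]u\|_{\cY^0}&\le C[\gamma]_k\|\pa u\|_{\cO^{p;k}}.\label{A2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{angular},
\begin{align*}
\gamma^{0j}\pa_j\pa_t&=\gamma^{0r}\pa_r\pa_t+\gamma^{0j}\nabla_j^\perp\pa_t,\\
\gamma^{ij}\pa_i\pa_j&=\gamma^{rr}\omega^l\pa_r\pa_l+\gamma^{ij}\nabla_i^\perp\pa_j+\gamma^{ij}\omega_i\omega^l\nabla_j^\perp\pa_l ,
\end{align*}
and each $\nabla^\perp$ supplies a factor $r^{-1}$. We use these identities for $\chi\gamma$; the rest of $\gamma$ has compact support. This gives
\[
\cA_\gamma=\sum_{|J|\le1}a^\alpha_JZ^J\pa_\alpha,\qquad \|a^\alpha_J\|_{\cO^{5/4;k}}\le C[\gamma]_k .
\]
Since $5/4>13/12$, \eqref{A1} follows from Lemma~\ref{lem:product} and \eqref{OinY}. Every term on the left of \eqref{A2} is a combination of products $(Z^Ja)(Z^{J'}\pa u)$ with $|J|,|J'|\le k$ and $|J|+|J'|\le k+1$, so \eqref{product} applies.
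\end{proof}

We also need to take potentials of static functions.

\begin{lemma}\label{lem:conv}
Let $K$ be a radial function on $\R^n$ whose distributional derivatives of order $m$ are functions bounded by $C|x|^{j-n}$, where $0<j<a<n$. Then $u\mapsto(\pa^mK)*u$ maps static functions in $\cO^{a;k}$ boundedly to $\cO^{a-j;k}$. Convolution with a radial, integrable, compactly supported function is bounded on every $\cO^{a;k}$.
\end{lemma}

\begin{proof}
Convolution with a radial function commutes with the generators, so it suffices to prove the bounds without derivatives. The last statement is then clear. The pointwise bound is the elementary estimate
\begin{equation}\label{riesz}
|x|^{j-n}*\ang x^{-a}\le C\ang x^{j-a}.
\end{equation}
For the $L^2$ bound, the operator has norm at most $C2^{(j-n)\max(l,l')+n(l+l')/2}$ from $L^2(\ang x\sim2^{l'})$ to $L^2(\ang x\sim2^l)$. With the weights inserted this becomes $C2^{-(n-a)(l-l')}$ for $l\ge l'$ and $C2^{-(a-j)(l'-l)}$ for $l\le l'$. Schur's test concludes the proof.
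\end{proof}

\section{Proof of Theorem~\ref{thm:linear}}\label{sec:linear}

We first prove an a priori estimate without module regularity. We then solve the equation with finitely many harmonics, where it is an elliptic system of Helmholtz type, and pass to the limit. Let $\Pi_\Lambda$ be the projection onto the harmonics $e^{-i\lambda t}$ with $|\lambda|\le\Lambda$, and let $\Pi_\infty$ be the identity.

\subsection{The anisotropic estimate}

\begin{prop}\label{prop:apriori}
Suppose $\gamma\in C^1$ and $|\gamma|+\ang r|\pa\gamma|\le\kappa\ang r^{-1/4}$, with $\kappa$ sufficiently small. Let $0\le\Lambda\le\infty$. If $u=\Pi_\Lambda u\in H^2_\loc$ and $\|u\|_+<\infty$, then
\[
\|u\|_+\le C\|\Pi_\Lambda P_\gamma u\|_{1/2+\delta}.
\]
Neither $C$ nor the bound on $\kappa$ depends on $\Lambda$.
\end{prop}

\begin{proof}
Let $A(r),B(r)$ be smooth and compactly supported on $[0,\infty)$, with $B(0)=0$. Put $Y=A\pa_t+B\pa_r$ and $c=(n-1)B/(2r)$; these are Lipschitz on $X$. Integration by parts on $X$ gives
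\begin{align*}
\int\Box u\;Au_t&=\int A'u_tu_r,\\
\int\Box u\;Bu_r&=\int\Big(\frac{B'}2+c\Big)\big(u_t^2-|\nabla u|^2\big)+B'u_r^2+\frac Br|\nabla^\perp u|^2,\\
\int\Box u\;cu&=\int c\,\big(|\nabla u|^2-u_t^2\big)-\frac12(\Delta c)u^2 .
\end{align*}
Adding these, we find that $\int\Box u\,(Yu+cu)$ equals
\begin{equation}\label{bulk}
\int\frac{A'}2(Lu)^2+\frac{B'-A'}2(u_t^2+u_r^2)+\Big(\frac Br-\frac{B'}2\Big)|\nabla^\perp u|^2-\frac12(\Delta c)u^2 .
\end{equation}
Take $\varphi=(1+r)^{2\delta}$, $\psi_R=1-\chi(r/R)$, and
\[
A=\psi_R\,\varphi,\qquad B=\psi_R\,(\varphi-\varphi^{-1}).
\]
For $r\le R$ we have $A'\sim\ang r^{2\delta-1}$ and $B'-A'\sim\ang r^{-2\delta-1}$. In this region $B$ is concave, so $B\ge rB'$. Therefore $B/r-B'/2\ge B/(2r)\sim\ang r^{2\delta-1}$, and
\[
-\Delta\Big(\frac Br\Big)=-\frac{B''}r+\frac{n-3}{r^3}(B-rB')\ge-\frac{B''}{r}\ge C^{-1}\ang r^{2\delta-3}.
\]
For $r\ge R$ the four coefficients in \eqref{bulk} are bounded in absolute value by the same powers of $r$. Since $\|u\|_+<\infty$, that region contributes $o(1)$ as $R\to\infty$. Hence \eqref{bulk} is at least $C^{-1}\|u\|_+^2-o(1)$.

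For the perturbation we have
\begin{multline*}
\int\cA_\gamma u\,(Yu+cu)=\frac12\int\pa_\nu(Y^\nu\gamma^{\alpha\beta})\pa_\alpha u\,\pa_\beta u\\
-\int\gamma^{\alpha\beta}\pa_\beta u\,\big(\pa_\alpha Y^\nu\,\pa_\nu u+c\,\pa_\alpha u+u\,\pa_\alpha c\big).
\end{multline*}
Uniformly in $R$, $|Y|+\ang r(|\pa Y|+|c|)+\ang r^2|\pa c|\le C\ang r^{2\delta}$. As $4\delta\le1/4$, the last display is bounded by
\[
C\kappa\int\ang r^{2\delta-5/4}\big(|\pa u|^2+\ang r^{-2}u^2\big)\le C\kappa\|u\|_+^2 .
\]

Finally, $Y+c$ commutes with $\Pi_\Lambda$, and $Y=\psi_R(\varphi L-\varphi^{-1}\pa_r)$. Hence $\|Yu+cu\|_{-1/2-\delta}\le C\|u\|_+$, and
\[
\Big|\int P_\gamma u\,(Yu+cu)\Big|\le C\|\Pi_\Lambda P_\gamma u\|_{1/2+\delta}\|u\|_+ .
\]
The estimate follows on letting $R\to\infty$.
\end{proof}

\subsection{Invertibility on module regularity spaces}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Uniqueness follows from Proposition~\ref{prop:apriori}. For existence, suppose first that $\gamma$ and $F$ are smooth and supported in $X_R=\{r<R\}$. Fix $\Lambda<\infty$ and let $\mathcal H=\Pi_\Lambda L^2(X_R)$.

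On the harmonic $e^{-i\lambda t}$, the operator $\Box$ acts as $-\Delta-\lambda^2$. Let $\Box_+^{-1}$ act on this harmonic by the resolvent $(-\Delta-(\lambda+i0)^2)^{-1}$ if $\lambda\ne0$, and by the Newton potential if $\lambda=0$. It maps $\mathcal H$ continuously to $H^2_\loc$. By the classical form of the free resolvent kernel, for $\phi\in\mathcal H$ and large $r$ each nonzero harmonic of $u=\Box_+^{-1}\phi$ is $e^{-i\lambda(t-r)}$ times a symbol of order $-(n-1)/2$. The zero harmonic is a symbol of order $2-n$. Thus $\|u\|_+<\infty$, and $u\in\cX^k$ if $\phi\in C_c^\infty$.

For $0\le s\le1$ consider the bounded operator on $\mathcal H$ given by
\[
T_s\phi=\Pi_\Lambda P_{s\gamma}u=\phi+s\Pi_\Lambda\cA_\gamma u,\qquad u=\Box_+^{-1}\phi .
\]
Let $C'$ denote constants that may depend on $R$ and $\Lambda$. Time derivatives are bounded on the range of $\Pi_\Lambda$, so the interior elliptic estimate gives $\|\nabla^2u\|_{L^2(X_R)}\le C\|\phi\|+C'\|u\|_+$. It follows that
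\[
\|\phi\|\le\|T_s\phi\|+C[\gamma]_k\|\phi\|+C'\|u\|_+ .
\]
The middle term can be absorbed, and $\|u\|_+\le C'\|T_s\phi\|$ by Proposition~\ref{prop:apriori}. So $T_s$ is bounded below uniformly in $s$. Since $T_0$ is the identity, $T_1$ is invertible by the method of continuity.

We have found $u=\Box_+^{-1}\phi$ with $\Pi_\Lambda P_\gamma u=\Pi_\Lambda F$. This is a finite elliptic system with smooth coefficients for the harmonics of $u$. Hence $u$ is smooth, $\phi=\Pi_\Lambda(F-\cA_\gamma u)\in C_c^\infty$, and $u\in\cX^k$. Moreover
\[
\Pi_\Lambda P_\gamma Z^Iu=\Pi_\Lambda\big(Z^IF-[Z^I,\cA_\gamma]u\big),\qquad \Box u=\Pi_\Lambda(F-\cA_\gamma u).
\]
Proposition~\ref{prop:apriori}, \eqref{A2} and Proposition~\ref{prop:decay} now give
\[
\|u\|_{\cX^k}\le C\|F\|_{\cY^k}+C[\gamma]_k\|u\|_{\cX^k},
\]
with $C$ independent of $R$ and $\Lambda$. The last term can be absorbed.

In general, we multiply $\gamma$ and $F$ by $\psi_R$ and mollify. This gives smooth compactly supported $\gamma_j$ and $F_j$ with $[\gamma_j]_k\le C[\gamma]_k$, $\gamma_j\to\gamma$ in $H^{k+1}_\loc$, and $F_j\to F$ in $\cY^k$. The corresponding solutions, with $\Lambda=j$, are bounded in $\cX^k$. Any weak limit is the required $w$.
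\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

From now on $k\ge2d+1$, so the preceding results hold for both $k$ and $k-1$.

\subsection{The reduced equations and the incoming wave}

For a one-form $\xi$ write $(S\xi)_{\mu\nu}=\pa_\mu\xi_\nu+\pa_\nu\xi_\mu$. Given a static one-form $G$, let
\[
W^\mu=g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}-g^{\mu\nu}G_\nu ,
\]
where $\Gamma$ denotes the Christoffel symbols of $g=\eta+h$. When $G=0$, the equation $W=0$ is the wave gauge condition. We shall solve the reduced equation
\begin{equation}\label{reduced0}
2\Ric(g)=\mathcal L_Wg\end{equation}
and then prove that $W=0$.

Recall that $2\Ric_{\mu\nu}+g^{\alpha\beta}\pa_\alpha\pa_\beta g_{\mu\nu}$ equals $S$ applied to the one-form $g_{\mu\nu}g^{\alpha\beta}\Gamma^\nu_{\alpha\beta}$, up to terms quadratic in $\pa g$. Put
\[
\sigma=-1/g^{00},\qquad \gamma^{\alpha\beta}=\gamma^{\alpha\beta}(h)=\eta^{\alpha\beta}-\sigma g^{\alpha\beta}.
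\]
After multiplication by $\sigma$, equation \eqref{reduced0} takes the form
\begin{equation}\label{reduced}
P_\gamma h+S(\sigma G)=Q(h)+Q_1(h,G).
\end{equation}
Here $Q$ is quadratic in $\pa h$, and $Q_1$ is bilinear in $\pa h$ and $G$. Their coefficients are smooth functions of $h$. We note that
\begin{equation}\label{gammalin}
\gamma^{00}=0,\qquad \gamma^{0r}=-h_{0r}+O(h^2),\qquad \gamma^{rr}=h_{00}+h_{rr}+O(h^2).
\end{equation}

The incoming wave is
\[
h_-=\chi(r)\,r^{-(n-1)/2}f(t+r,\omega).
\]
It has time average zero. By the identity used in \eqref{radial}, for $r\ge2$ the function $\Box h_-$ is $r^{-(n+3)/2}$ times a combination of $f$ and $\Delta_{\Sp}f$. Hence
\begin{equation}\label{incoming}
\|h_-\|_{\cO^{p;k+2}}+\|\Box h_-\|_{\cY^k}\le C\ep .
\end{equation}

\subsection{The mean field in four space dimensions}

Let $E$ be the Newton kernel, so that $-\Delta E$ is the Dirac mass. For $n=4$ fix a radial $\rho\in C_c^\infty(\R^4)$ of integral one. \emph{For $n\ge5$ put $\rho=0$.} Given a static symmetric tensor $q$, define
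\begin{gather*}
m=\rho*E*q,\qquad \xi_0(x)=-\int_0^1x^jm_{0j}(sx)\,ds,\\
\xi_i(x)=-\frac12\int_0^1\big(x^jm_{ij}(sx)+x_i\,m_{00}(sx)\big)\,ds,\\
b=b[q]=m+S\xi,\qquad G=G[q]=\Delta\xi .
\end{gather*}
All of these vanish when $n\ge5$. By construction $\pa_r\xi_0=-m_{0r}$ and $2\pa_r(\omega^i\xi_i)=-m_{00}-m_{rr}$. Therefore
\begin{equation}\label{bprop}
b_{0r}=0,\qquad b_{00}+b_{rr}=0,\qquad \Box b+SG=\rho*q .
\end{equation}

\begin{lemma}\label{lem:b}
Let $n=4$ and $\|q\|_{\cO^{2p;k}}\le1$. Then $b$ is bounded in $\cO^{7/8;k}$, and $\pa b$, $\pa^2b$, $G$, $\pa G$ are bounded in $\cO^{15/8;k}$. Also $|\pa G|\le C\ang r^{-23/8}$. The same holds with $k-1$ in place of $k$.
\end{lemma}

\begin{proof}
Here $2p=3-2\delta$. Apply Lemma~\ref{lem:conv} to $K=\rho*E$, with $j=2$ for $K$, with $j=1$ for $\pa K$, and with $j=\delta$ for $\pa^2K$ and $\pa^3K$. We obtain
\begin{equation}\label{mbounds}
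m\in\cO^{7/8;k},\qquad \pa m\in\cO^{15/8;k},\qquad \pa^2m,\ \pa^3m\in\cO^{23/8;k}.
\end{equation}
Every derivative of $m$ is bounded on the unit ball.

Let $H_jv(x)=\int_0^1s^jv(sx)\,ds$. Then $\pa H_j=H_{j+1}\pa$, and $H_j$ commutes with rotations. For $a>0$ and $0<s\le1$ we have $\ang{sx}^{-a}\le s^{-a}\ang x^{-a}$, and
\begin{align*}
\int\ang x^{2a-4}|v(sx)|^2dx&=s^{-2a}\int(s^2+|y|^2)^{a-2}|v(y)|^2dy\\
&\le Cs^{-2a}\Big(\|v\|_{a-2}^2+\sup_{|y|\le1}|v|^2\Big).
\end{align*}
Hence $H_j$ preserves the order $a$ of the functions in \eqref{mbounds} whenever $a<j+1$. It follows that \eqref{mbounds} also holds for $H_0m$. The components of $\xi$ are combinations of $x^jH_0m_{\mu\nu}$. So $\pa\xi\in\cO^{7/8;k}$ and $\pa^2\xi,\pa^3\xi\in\cO^{15/8;k}$, which proves the first assertion.

Next, $r\pa_r\xi$ is a combination of the functions $x^jm_{\mu\nu}$. By \eqref{mbounds},
\[
r\pa_rG=\Delta(r\pa_r\xi)-2G=O(\ang r^{-15/8}).
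\]
The functions $\Omega_{ij}G$ satisfy the same bound, and \eqref{angular} gives the estimate for $\pa G$.
\end{proof}

\subsection{Contraction mapping}

Let $\cB^k$ be the space of pairs $(q,w)$ of symmetric tensors, with $q$ static, normed by
\[
\|(q,w)\|_{\cB^k}=\|q\|_{\cO^{2p;k}}+\|w\|_{\cX^k}+\|\bar w\|_{\cO^{5/4;k}} .
\]
Suppose $\|(q,w)\|_{\cB^k}\le\theta$, where $\theta$ is small and $\ep\le\theta$. Put
\[
h=h_-+b[q]+w,\qquad \gamma=\gamma(h),\qquad \sigma=\sigma(h).
\]
We claim that
\begin{equation}\label{hbounds}
\|(h,\gamma,\sigma-1)\|_{\cO^{7/8;k}}+\|\pa(h,\gamma,\sigma)\|_{\cO^{p;k}}+[\gamma]_k\le C\theta .
\end{equation}
The first two bounds follow from \eqref{incoming}, Proposition~\ref{prop:decay}, and Lemmas~\ref{lem:b} and \ref{lem:product}. For the third, \eqref{bprop} shows that $b$ does not contribute to the linear terms in \eqref{gammalin}. What remains is $h_-+w\in\cO^{5/4;k}$, together with the quadratic terms, which lie in $\cO^{7/4;k}$.

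We define $\Phi(q,w)=(q',w')$ as follows. Let
\[
q'=\overline{Q(h)},\qquad b'=b[q'],\qquad G'=G[q'],
\]
and require $h'=h_-+b'+w'$ to solve the linear equation
\begin{equation}\label{iteration}
P_\gamma h'+S(\sigma G')=Q(h)+Q_1(h,G').
\end{equation}
A fixed point of $\Phi$ thus gives a solution of \eqref{reduced}.

\begin{prop}\label{prop:fixed}
There are $C_0,\theta_0>0$ such that, if $C_0\ep\le\theta\le\theta_0$, then $\Phi$ maps the closed ball of radius $\theta$ in $\cB^k$ to itself and has exactly one fixed point there.
\end{prop}

\begin{proof}
By \eqref{bprop}, equation \eqref{iteration} says that $P_\gamma w'=F$, where
\begin{align*}
F={}&-\Box h_--\cA_\gamma h_-+Q(h)-\rho*q'\\
&-\cA_\gamma b'-S\big((\sigma-1)G'\big)+Q_1(h,G').
\end{align*}
The first two terms are controlled by \eqref{incoming} and \eqref{A1}. The tensors $Q(h)$, $q'$ and $\rho*q'$ are $O(\theta^2)$ in $\cO^{2p;k}$. The second line is present only for $n=4$, and by Lemma~\ref{lem:b} and \eqref{hbounds} it is $O(\theta^3)$ in $\cO^{11/4;k}$. Both spaces lie in $\cY^k$ by \eqref{OinY}, since $p>13/12$ and, for $n=4$, $p+13/12=61/24<11/4$. Theorem~\ref{thm:linear} therefore defines $w'$, with
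\[
\|w'\|_{\cX^k}\le C(\ep+\theta^2).
\]

We must improve the decay of $\bar w'$. Averaging \eqref{iteration} in time gives
\[
-\Delta\bar w'=q'-\rho*q'-\pa_i\overline{\gamma^{i\beta}\pa_\beta h'}-S\big((\bar\sigma-1)G'\big)+\overline{Q_1(h,G')} .
\]
We claim that consequently
\begin{equation}\label{mean}
\begin{aligned}
\bar w'={}&(E-\rho*E)*q'-\pa_iE*\overline{\gamma^{i\beta}\pa_\beta h'}\\
&-E*S\big((\bar\sigma-1)G'\big)+E*\overline{Q_1(h,G')},
\end{aligned}
\end{equation}
where the derivatives in $S$ are placed on $E$. We first check that each term on the right is $O(\theta^2)$ in $\cO^{5/4;k}$, using Lemma~\ref{lem:conv}.
\begin{itemize}
\item For $n\ge5$ the first term lies in $\cO^{2p-2;k}$, and $2p-2>5/4$. For $n=4$ the kernel $E-\rho*E$ is integrable and has compact support, by the mean value property, so this term lies in $\cO^{2p;k}$.
\item Both $\gamma\,\pa h'$ and $(\sigma-1)G'$ lie in $\cO^{9/4;k}$, because $7/8+p\ge7/3$. Here we take $j=1$.
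\item For $n=4$, $Q_1\in\cO^{10/3;k}\subset\cO^{13/4;k}$. Here we take $j=2$.
\end{itemize}
The difference of the two sides of \eqref{mean} is harmonic. Its mean square over $\{R<r<2R\}$ tends to zero, since $\|\bar w'\|_{-3/2+\delta}<\infty$. It therefore vanishes, which proves \eqref{mean}. Altogether $\|\Phi(q,w)\|_{\cB^k}\le C(\ep+\theta^2)$, so $\Phi$ preserves the ball.

Now take two points of the ball, at distance $D$ in the weaker norm $\cB^{k-1}$. By the Lipschitz statement in Lemma~\ref{lem:product} and the linearity of $q\mapsto b[q]$, the differences of the quantities in \eqref{hbounds} are $O(D)$ at order $k-1$. We have
\[
P_{\gamma_1}(w_1'-w_2')=F_1-F_2-\cA_{\gamma_1-\gamma_2}w_2' .
\]
The term $\Box h_-$ cancels in $F_1-F_2$, and every other term contains a factor of size $O(\theta)$ in addition to a difference. The estimates above, at order $k-1$, thus bound $q_1'-q_2'$ and $F_1-F_2$ by $C\theta D$. By \eqref{A1} at order $k-1$,
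\[
\|\cA_{\gamma_1-\gamma_2}w_2'\|_{\cY^{k-1}}\le C[\gamma_1-\gamma_2]_{k-1}\|\pa w_2'\|_{\cO^{p;k}}\le C\theta D .
\]
Theorem~\ref{thm:linear} gives $\|w_1'-w_2'\|_{\cX^{k-1}}\le C\theta D$. Subtracting the two formulas \eqref{mean} gives the same bound for $\bar w_1'-\bar w_2'$ in $\cO^{5/4;k-1}$.

So $\Phi$ is a contraction in the $\cB^{k-1}$ metric. The closed ball of $\cB^k$ is complete in this metric, because its norm is lower semicontinuous under convergence in distributions.
\end{proof}

From now on $(q,w)$ is the fixed point for $\theta=C_0\ep$. The metric $g=\eta+h_-+b+w$ lies in $H^{k+1}_\loc$, satisfies $\|h\|_{C^2}\le C\ep$, and solves \eqref{reduced0}.

\subsection{The gauge condition}

There is no initial surface from which to propagate the gauge. The radiation condition takes its place.

\begin{prop}
We have $W=0$, and hence $\Ric(g)=0$.
\end{prop}

\begin{proof}
We first show that $\|W\|_+<\infty$. Let $\ell_\mu(h)=\eta^{\alpha\beta}(\pa_\alpha h_{\beta\mu}-\frac12\pa_\mu h_{\alpha\beta})$. Then
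\[
\eta_{\mu\nu}W^\nu=\ell_\mu(w)+\ell_\mu(h_-)+\ell_\mu(b)-G_\mu\quad\text{modulo }\cO^{p+7/8;k}.
\]
The first term has finite norm because $w\in\cX^k$. In the second, the terms in which the derivative falls on the argument $t+r$ vanish by \eqref{TT}, so $\ell(h_-)\in\cO^{p+1;k}$. For $n=4$ the remaining two terms lie in $\cO^{15/8;k}$. Thus every term but the first lies in $\cO^{p+2\delta;k}$, and $\|\cdot\|_+$ is finite on that space.

The contracted Bianchi identity, applied to \eqref{reduced0}, says that the trace reversal of $\mathcal L_Wg$ is divergence free. Equivalently, $g^{\alpha\beta}(\mathcal L_W\Gamma)^\mu_{\alpha\beta}=0$. In coordinates this reads
\[
g^{\alpha\beta}\big(\pa_\alpha\pa_\beta W^\mu+W^\nu\pa_\nu\Gamma^\mu_{\alpha\beta}-\Gamma^\nu_{\alpha\beta}\pa_\nu W^\mu+2\Gamma^\mu_{\alpha\nu}\pa_\beta W^\nu\big)=0 .
\]
The coefficient $\pa\Gamma$ decays too slowly to be estimated directly. However, by the definition of $W$,
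\[
g^{\alpha\beta}\pa_\nu\Gamma^\mu_{\alpha\beta}=\pa_\nu W^\mu+\pa_\nu(g^{\mu\alpha}G_\alpha)-(\pa_\nu g^{\alpha\beta})\Gamma^\mu_{\alpha\beta}.
\]
The last two terms are $O(\ep\ang r^{-2})$, by Lemma~\ref{lem:b} and \eqref{hbounds}. We regard $W^\nu\pa_\nu W^\mu$ as a first order term with coefficient $W=O(\ep\ang r^{-p})$. Hence
\[
|P_\gamma W|\le C\ep\big(\ang r^{-p}|\pa W|+\ang r^{-2}|W|\big).
\]
Since $p\ge1+2\delta$, Proposition~\ref{prop:apriori} gives $\|W\|_+\le C\ep\|W\|_+$. So $W=0$.
\end{proof}

\subsection{Outgoing data and the mean field}

We prove part (i) of Theorem~\ref{thm:main}. We have $\tilde h=h_-+\tilde w$ and $\bar h=b+\bar w$. So \eqref{expansion} and the derivative bounds follow from Proposition~\ref{prop:decay} and Lemma~\ref{lem:b}. These results also give
\begin{equation}\label{sharp}
|\pa^jh|\le C\ep\ang r^{-(n-1)/2},\qquad 1\le j\le5,
\end{equation}
and therefore $q=O(\ang r^{1-n})$.

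If $n\ge5$, then $h=O(\ang r^{-5/4})$. Inserting this in \eqref{mean} and using \eqref{riesz}, we get $\bar h=O(\ang r^{-(n-1)/2})$. Hence $\gamma\,\pa h=O(\ang r^{1-n})$, and a second application gives $\bar h=O(\ang r^{3-n})$.

If $n=4$, then $\bar w=O(r^{-5/4})$, while \eqref{riesz} gives $m=O(\ang r^{-1})$ and $\pa m=O(\ang r^{-2})$. The formula for $\xi$ then gives $b=O(r^{-1}\log r)$.

\subsection{Geodesics and Killing fields}

We prove (ii). Causal curves satisfy $|dx/dt|\le2$, so the level sets of $t$ are Cauchy surfaces. For completeness it suffices to show that the Euclidean speed $|\dot z|$ is bounded along every geodesic $z(s)=(t(s),x(s))$.

If $|\dot x|<|\dot z|/2$ throughout, then $|\dot z|^2\le-4g(\dot z,\dot z)$, which is constant. Otherwise we may assume that $|\dot z(0)|=1$ and $|\dot x(0)|\ge1/2$. As long as $|\dot z-\dot z(0)|\le1/4$, the component of $x$ in the direction of $\dot x(0)$ increases at rate at least $1/4$. By \eqref{sharp} we then have
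\[
|\dot z-\dot z(0)|\le C\ep\int\ang{x(s)}^{-3/2}ds\le C\ep .
\]
By continuity this holds along the whole geodesic.

For (iii), let $O$ be the nonempty open set of $\omega$ such that $f(\cdot,\omega)\not\equiv0$. Consider points $z_j=(t_j,r_j\omega_j)$ with $r_j\to\infty$ and $\omega_j\to\omega\in O$. By \eqref{sharp}, $g_j=g(z_j+\cdot)$ tends to $\eta$ in $C^5_\loc$, and the covariant tensors $\mathcal R_j=r_j^{(n-1)/2}\mathrm{Riem}(g_j)$ are bounded in $C^3_\loc$. Along a subsequence, $\mathcal R_j\to\mathcal R$ in $C^2_\loc$, and $t_j+r_j\to s_0$ in $\T$.

Only the linearized curvature contributes to $\mathcal R$. After we apply the constant vector field $\pa_t+\omega\cdot\nabla$, the contributions of $w$ and $b$ disappear, by \eqref{pointwise} and Lemma~\ref{lem:b}. Since $f_{0\mu}=0$, what remains is, up to the sign convention for curvature,
\begin{equation}\label{curv}
(\pa_t+\omega\cdot\nabla)\mathcal R_{0i0l}=-\pa_s^3f_{il}(s_0+t+\omega\cdot x,\omega).
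\end{equation}
As $f(\cdot,\omega)$ is nonzero and has mean zero, $\pa_s^4f(\cdot,\omega)\not\equiv0$. In particular $g$ is not flat on any region $\{r>R\}$.

\begin{lemma}\label{lem:killing}
Let $K$ be a future timelike Killing field on $\{r>R\}\subset\R^{1+n}$. For every sequence $z_j$ as above, $K(z_j)/K^0(z_j)\to(1,-\omega)$.
\end{lemma}

\begin{proof}
It suffices to show that every subsequence has a further subsequence with this limit. Put
\[
K_j=\frac{K(z_j+\cdot)}{|K(z_j)|+|\nabla K(z_j)|}.
\]
A Killing field and its covariant derivative satisfy a linear differential equation along each curve, whose coefficients are the Christoffel symbols and the curvature. So a subsequence of $K_j$ converges in $C^1_\loc(\R^{1+n})$ to a nonzero Killing field $a+Mz$ of $\eta$, which is nowhere spacelike.

Letting $z\to\infty$, we see that the range of $M$ contains no spacelike vector, so it has dimension at most one. But $\eta M$ is antisymmetric and has even rank. Hence $M=0$, and $a=(a^0,\mathbf a)$ satisfies $a^0>0$ and $|\mathbf a|\le a^0$.

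From $\mathcal L_{K_j}\mathcal R_j=0$ we obtain $a^\nu\pa_\nu\mathcal R=0$. By \eqref{curv}, $a^0+\omega\cdot\mathbf a=0$. This forces $\mathbf a=-a^0\omega$.
\end{proof}

Suppose that such a field $K$ exists. Choose $\omega_0\in O$, a unit vector $v\perp\omega_0$, and $c>0$ so small that $\omega_\pm=(\omega_0\pm cv)/\sqrt{1+c^2}$ lie in $O$. For large $\tau$, let $z(s)$ be the geodesic through $(0,\tau\omega_0)$ with velocity $(0,v)$. By \eqref{sharp}, for $|s|\le c\tau$ it stays in $\{r>\tau/2\}$ and has $\dot z=(0,v)+O(\tau^{-1/2})$. By Lemma~\ref{lem:killing}, at $s=\pm c\tau$ we have
\[
g(K,\dot z)/K^0\longrightarrow-\omega_\pm\cdot v=\mp\frac c{\sqrt{1+c^2}}\qquad\text{as }\tau\to\infty .
\]
So $g(K,\dot z)$ changes sign. This is impossible, since it is constant along a geodesic. This proves (iii).

\subsection{Uniqueness and symmetry}

\begin{prop}\label{prop:unique}
Let $n\ge5$. There is $\theta_1>0$ such that, for small $\ep$, $g$ is the only periodic vacuum metric in wave gauge for which $w=g-\eta-h_-$ satisfies $\|w\|_{\cX^k}+\|\bar w\|_{\cO^{5/4;k}}\le\theta_1$.
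\end{prop}

\begin{proof}
Any such metric $\eta+h$ solves \eqref{reduced} with $G=0$. If $\theta_1$ and $\ep$ are small, the pair $(\overline{Q(h)},w)$ lies in the ball of radius $\theta_0$. By the uniqueness in Theorem~\ref{thm:linear} it is a fixed point of $\Phi$, so Proposition~\ref{prop:fixed} applies.
\end{proof}

In all dimensions $n\ge4$, every operation in the definitions of $h_-$ and $\Phi$ commutes with time translations and rotations. For the inverse of $P_\gamma$ this follows from uniqueness. The fixed point is the limit of the iterates of $(0,0)$, which proves (iv). This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:helical}]
Let $R_s$ be the rotation through angle $s$ in the $(x_1,x_2)$-plane. Take a nonzero smooth traceless symmetric two-tensor $f_0$ on $\Sp$ whose average under these rotations vanishes. For example, subtract its average from any such tensor that is not invariant. Let $f(s,\cdot)$ be a small multiple of $(R_s)_*f_0$. This is an incoming datum, and $h_-$ is invariant under the maps $(t,x)\mapsto(t+s,R_sx)$. By (iv) so is $g$, and (ii) and (iii) give the remaining assertions.
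\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
Let $(F,\zeta)$ denote either $(f,\,dt+dr)$ or $(f_+,\,dt-dr)$. We raise indices and take traces with $\eta$, and write $F'=\pa_sF$. The coefficient of $r^{-(n-1)/2}$ in $2\Ric_{\mu\nu}$ is the sum over the two waves of $\zeta_\mu V''_\nu+\zeta_\nu V''_\mu$, where
\[
V_\nu=\zeta^\alpha F_{\alpha\nu}-\tfrac12\zeta_\nu\tr F .
\]
For $f$ we have $V=0$ by \eqref{TT}. Hence $V''=0$ for $f_+$, and $V=0$ because it has mean zero.

Next we use
\[
0=\Ric_{00}=\pa_\alpha\Gamma^\alpha_{00}-\pa_t\Gamma^\alpha_{\alpha0}+\Gamma^\alpha_{\alpha\beta}\Gamma^\beta_{00}-\Gamma^\alpha_{0\beta}\Gamma^\beta_{0\alpha}.
\]
Each wave contributes $\frac12r^{-(n-1)/2}(\zeta_\alpha F'_{\beta\nu}+\zeta_\beta F'_{\alpha\nu}-\zeta_\nu F'_{\alpha\beta})$ to $\Gamma_{\nu\alpha\beta}$, and the rest is $o(r^{-(n-1)/2})$. Since $V=0$, the interaction of a wave with itself contributes to the quadratic terms $r^{1-n}$ times
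\[
\tfrac14(\tr F')^2-\tfrac14\Big(F'_{\alpha\beta}F'^{\alpha\beta}+\tfrac12(\tr F')^2\Big)=-\tfrac14|F'_\perp|^2 .
\]
Here $F_\perp$ is the restriction of $F$ to the tangent space of the sphere. The equality follows from $V=0$ by expanding in a null frame.

Integrate over $X$ against $\phi_R=\phi(r/R)$, where $0\le\phi\in C_c^\infty(1,2)$ has integral one. After integration in $t$ and $\omega$, the cross terms between the two waves give a periodic function of $r$ with mean zero, so they contribute $O(1)$. Also $\Gamma^i_{00}=\pa_th_{0i}-\frac12\pa_ih_{00}+o(r^{2-n})$. We obtain
\[
-\frac12\int_X\bar h_{00}\,\Delta\phi_R=\frac R4\Big(\|f'\|^2_{L^2}+\|(f_+')_\perp\|^2_{L^2}\Big)+o(R).
\]
If $\bar h_{00}=o(r^{3-n})$, the left side is $o(R)$, which contradicts $f\neq0$. When $n=3$, the hypotheses include $\bar h=\bar e=o(1)$, so no such metric exists.
\end{proof}

\begin{thebibliography}{99}

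\bibitem{AS} S. Alexakis and V. Schlue, \emph{Non-existence of time-periodic vacuum space-times}, J. Differential Geom. 108 (2018).

\bibitem{BHS} R. Beig, J. M. Heinzle and B. G. Schmidt, \emph{Helically symmetric $N$-particle solutions in scalar gravity}, Phys. Rev. Lett. 98 (2007).

\bibitem{BST} J. Bi\v c\'ak, M. Scholtz and P. Tod, \emph{On asymptotically flat solutions of Einstein's equations periodic in time I}, Class. Quantum Grav. 27 (2010).

\bibitem{BD} J. K. Blackburn and S. Detweiler, \emph{Close black-hole binary systems}, Phys. Rev. D 46 (1992).

\bibitem{Bon} H. Bondi, \emph{Gravitational waves in general relativity XVI. Standing waves}, Proc. R. Soc. Lond. A 460 (2004).

\bibitem{CS} A. Chatzikaleas and J. Smulevici, \emph{Nonlinear periodic waves on the Einstein cylinder}, Anal. PDE 17 (2024).

\bibitem{CSR} O. Chodosh and Y. Shlapentokh-Rothman, \emph{Time-periodic Einstein--Klein--Gordon bifurcations of Kerr}, Comm. Math. Phys. 356 (2017).

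\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, World Scientific, 2010.

\bibitem{DHS} \'O. Dias, G. Horowitz and J. Santos, \emph{Gravitational turbulent instability of anti-de Sitter space}, Class. Quantum Grav. 29 (2012).

\bibitem{FM} F. Ficek and M. Maliborski, \emph{New time-periodic solutions to the cubic conformal wave equation on $\mathbb S^3$: I Spherical symmetry}, arXiv:2610.32600.

\bibitem{FUS} J. L. Friedman, K. Ury\=u and M. Shibata, \emph{Thermodynamics of binary black holes and neutron stars}, Phys. Rev. D 65 (2002).

\bibitem{Fr} H. Friedrich, \emph{On the hyperbolicity of Einstein's and other gauge field equations}, Comm. Math. Phys. 100 (1985).

\bibitem{GHS} J. Gell-Redman, A. Hassell and J. Shapiro, \emph{Regularity of the scattering matrix for nonlinear Helmholtz eigenfunctions}, arXiv:2012.12505.

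\bibitem{GHSZ} J. Gell-Redman, A. Hassell, J. Shapiro and J. Zhang, \emph{Existence and asymptotics of nonlinear Helmholtz eigenfunctions}, SIAM J. Math. Anal. 52 (2020); arXiv:1908.04890.

\bibitem{GS} G. W. Gibbons and J. M. Stewart, \emph{Absence of asymptotically flat solutions of Einstein's equations which are periodic and empty near infinity}, Classical General Relativity, Cambridge Univ. Press, 1984.

\bibitem{Gut} S. Guti\'errez, \emph{Non trivial $L^q$ solutions to the Ginzburg--Landau equation}, Math. Ann. 328 (2004).

\bibitem{HMV} A. Hassell, R. Melrose and A. Vasy, \emph{Spectral and scattering theory for symbolic potentials of order zero}, Adv. Math. 181 (2004).

\bibitem{HV} P. Hintz and A. Vasy, \emph{The global non-linear stability of the Kerr--de Sitter family of black holes}, Acta Math. 220 (2018).

\bibitem{Isa} R. A. Isaacson, \emph{Gravitational radiation in the limit of high frequency II}, Phys. Rev. 166 (1968).

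\bibitem{IM} T. Ishii and K. Murata, \emph{Black resonators and geons in $\mathrm{AdS}_5$}, Class. Quantum Grav. 36 (2019).

\bibitem{MS} J. Metcalfe and C. D. Sogge, \emph{Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods}, SIAM J. Math. Anal. 38 (2006).

\bibitem{Mor} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. A 306 (1968).

\bibitem{Pap} A. Papapetrou, \emph{\"Uber periodische nichtsingul\"are L\"osungen in der allgemeinen Relativit\"atstheorie}, Ann. Physik (6) 20 (1957).

\bibitem{Sch} D. Scheider, \emph{Breather solutions of the cubic Klein--Gordon equation}, Nonlinearity 33 (2020).

\bibitem{Ste} H. Stephani, \emph{Some remarks on standing gravitational waves}, Gen. Relativity Gravitation 35 (2003).

\bibitem{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).

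\end{thebibliography}
\end{document}
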